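\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theo}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Rem}{Remark}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\as}{\alpha_{\rm st}}
\DeclareMathOperator{\length}{length}

\begin{document}

\title[The max--min formula for the effective Hamiltonian]{The max--min formula for the effective Hamiltonian and knots in the three-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The effective Hamiltonian of a Tonelli Hamiltonian $H$ on the $n$-torus equals $\inf_u\max_x H(x,P+Du)$, where $u$ ranges over smooth functions. We decide in which dimensions it also equals $\sup_u\min_x H(x,P+Du)$. For $n\geq 4$ it always does. For $n=3$ the formula fails, even for conformally flat geodesic flows and for an open set of potentials. The obstruction is knotting: for reversible systems the max--min is the critical value computed with unknotted loops only. We also prove that for $n\geq4$ two Tonelli sublevels can be disjoined by a Hamiltonian diffeomorphism if and only if the corresponding sublevels of the effective Hamiltonians are disjoint.
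\end{abstract}

\maketitle

\section{Introduction}

Let $\T^n=\R^n/\Z^n$, $n\geq 2$, and let $H:T^*\T^n=\T^n\times\R^n\to\R$ be a Tonelli Hamiltonian: it is of class $C^2$ and superlinear in $p$, and $\partial^2_pH$ is positive definite. We write $L$ for its Lagrangian. By a \emph{loop} we mean a piecewise smooth map $\g:\R/T\Z\to\T^n$, of any period $T=T(\g)>0$. Its homology class is $[\g]\in\Z^n$, and its action is $A_L(\g)=\int_0^TL(\g,\dot\g)\,dt$.

Aubry--Mather theory and the homogenization of Hamilton--Jacobi equations attach to $H$ the same convex superlinear function $\alpha:\R^n\to\R$. It is called \emph{Mather's $\alpha$-function} \cite{Mather} or the \emph{effective Hamiltonian} \cite{LPV}, and $\alpha(P)$ is the Ma\~n\'e critical value of the class $P\in H^1(\T^n;\R)=\R^n$. Every strict upper bound for $\alpha(P)$ is certified by a smooth function. This paper asks whether the same is true of lower bounds.

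\subsection{Formulas for the critical value}

The number $\alpha(P)$ has the following descriptions.

\begin{itemize}
\item[1)] {\sc Cell problem} \cite{LPV}. It is the only $k$ for which $H(x,P+Du)=k$ has a viscosity solution on $\T^n$.

\item[2)] {\sc Action of loops} (see \cite{CIPP}). With the supremum taken over all loops,
\begin{equation}\label{eq:loops}
\alpha(P)=\sup_{\g}\frac{P\cdot[\g]-A_L(\g)}{T(\g)}.
\end{equation}

\item[3)] {\sc Min--max formula} (Contreras, Iturriaga, G.~Paternain and M.~Paternain \cite{CIPP}).
\begin{equation}\label{eq:minmax}
\alpha(P)=\inf_{u\in C^\infty(\T^n)}\ \max_{x\in\T^n}H(x,P+Du(x)).
\end{equation}
\end{itemize}

Formula \eqref{eq:minmax} underlies both numerical methods \cite{GO} and the symplectic theory of $\alpha$ \cite{PPS,Viterbo}. Its counterpart from below is
\[
\sigma(P):=\sup_{u\in C^\infty(\T^n)}\ \min_{x\in\T^n}H(x,P+Du(x)).
\]
Thus $k<\sigma(P)$ if and only if $H(x,P+Du)=k$ has a smooth strict supersolution. Any two smooth functions have the same differential somewhere, so $\sigma\leq\alpha$. The problem is whether the \emph{max--min formula} $\sigma=\alpha$ holds.

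By 1), viscosity supersolutions exist for all $k\leq\alpha(P)$. But the proof of \eqref{eq:minmax} smooths a subsolution by convolution, using the convexity of the sets $\{p:H(x,p)\leq k\}$. Nothing of the kind is available for their complements.

The problem has two geometric forms. The first concerns the \emph{shape} of an open subset of $T^*\T^n$, introduced by Sikorav \cite{Sikorav} and Eliashberg \cite{Eliashberg}, which records the Liouville classes of the Lagrangian tori that it contains. Paternain, Polterovich and Siburg \cite{PPS} showed that the shape of $\{H<k\}$ is $\{\alpha<k\}$ and is realized by Lagrangian graphs. The Lagrangian graphs in the exterior $\{H>k\}$ realize the classes $\{\sigma>k\}$. The max--min formula says that only the level set $\{\alpha=k\}$ is left between the two.

For the second form, let $g$ be a Riemannian metric on $\T^n$, and put
\[
\|P\|_+=\inf_\omega\max_x|\omega_x|_g,\qquad \|P\|_-=\sup_\omega\min_x|\omega_x|_g,
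\]
where $\omega$ ranges over the closed $1$-forms of class $P$. Then $\|\cdot\|_+$ is the stable norm on cohomology, and the max--min formula for $H=\frac12|p|_g^2$ reads $\|\cdot\|_-=\|\cdot\|_+$.

The closest earlier work is \cite{PPS}, together with that of Eliashberg and Polterovich \cite{EP}, who used shapes to compare the stable norm with the growth of contact flows. For Riemannian metrics on $\T^2$ the equality is a consequence of the classical theory of minimal closed geodesics \cite{Hedlund}, and we regard it as known. We are not aware of an earlier answer in any dimension $n\geq3$.

\subsection{Main results}

The answer depends on the dimension.

\medskip
\noindent{\bf Theorem A.} {\it If $n\geq4$, then for every Tonelli Hamiltonian on $T^*\T^n$ and every $P\in\R^n$,
\[
\alpha(P)=\sup_{u\in C^\infty(\T^n)}\ \min_{x\in\T^n}H(x,P+Du(x)).
\]}

\noindent{\bf Theorem B.} {\it The max--min formula fails for $n=3$.
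\begin{enumerate}
\item For every $\kappa>0$ there is a smooth conformally flat metric on $\T^3$ such that $\|P\|_-\leq\kappa\|P\|_+$ for all $P\in\R^3$.
\item There are a class $P$ and a non-empty $C^0$-open set of smooth potentials $V$ on $\T^3$ such that $\sigma(P)<\alpha(P)$ for $H=\frac12|p|^2+V(x)$.
\end{enumerate}}
\medskip

In particular $V$ can be a trigonometric polynomial. Both theorems are explained by the following notion of unknottedness.

\begin{Def}
A loop is \emph{standard} if it is a smooth embedding and some diffeomorphism of $\T^n$ maps its image onto the circle $\T^1\times\{0\}$. We define $\as(P)$ by the right-hand side of \eqref{eq:loops}, with the supremum restricted to standard loops.
\end{Def}

We call $H$ \emph{reversible} if $H(x,-p)=H(x,p)$.

\medskip
\noindent{\bf Theorem C.} {\it Let $H$ be a Tonelli Hamiltonian on $T^*\T^n$.
\begin{enumerate}
\item If $n\neq3$, then $\sigma=\as$.
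\item If $n=3$, then $\sigma(P)=\as(P)$ whenever $\sigma(P)>\min\alpha$, and for all $P$ if $H$ is reversible.
\item If $n=2$, then $\sigma(P)=\alpha(P)$ whenever $\alpha(P)>\min\alpha$, and for all $P$ if $H$ is reversible.
\end{enumerate}}
\medskip

An elementary magnetic example in Section \ref{sec:examples} shows that the restriction in (3) is needed.

\begin{Cor}\label{cor:riem}
For every Riemannian metric on $\T^n$,
\[
\|P\|_-=\sup\Big\{\frac{P\cdot[\g]}{\length_g(\g)}:\ \g\text{ standard}\Big\}.
\]
In particular $\|\cdot\|_-$ is a norm. It equals the stable norm for all metrics on $\T^n$ if and only if $n\neq3$.
\end{Cor}

Theorem C leaves one case undetermined.

\medskip
\noindent{\bf Question I}: Does $\sigma(P)=\as(P)$ hold for non-reversible Hamiltonians on $T^*\T^3$ when $\sigma(P)\leq\min\alpha$?
\medskip

Theorem A moves a Lagrangian graph off a sublevel of $H$. The graph can be replaced by a second sublevel, which gives a converse to the Lagrangian intersection theorem for fibrewise convex sets.

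\medskip
\noindent{\bf Theorem D.} {\it Let $n\geq4$, and let $H_1,H_2$ be Tonelli Hamiltonians on $T^*\T^n$ with effective Hamiltonians $\alpha_1,\alpha_2$. The following are equivalent.
\begin{enumerate}
\item Some compactly supported Hamiltonian diffeomorphism $\Psi$ satisfies
\[\{H_1\leq0\}\cap\Psi(\{H_2\leq0\})=\emptyset.\]
\item The convex subsets $\{\alpha_1\leq0\}$ and $\{\alpha_2\leq0\}$ of $\R^n$ are disjoint.
\end{enumerate}}
\medskip

The obstruction in Theorem B concerns Lagrangian graphs only.

\medskip
\noindent{\bf Question II}: Does Theorem D hold for $n=3$?
\medskip

In Section \ref{sec:super} we turn a standard loop into a smooth supersolution and prove Theorem A. In Section \ref{sec:low} we go in the opposite direction and prove Theorem C. Theorem D is proved in Section \ref{sec:disj}. The proof of Theorem B, in Section \ref{sec:examples}, is independent of the other sections.

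\section{Smooth supersolutions}\label{sec:super}

In this section we prove Theorem A. Call a loop \emph{$(P,k)$-negative} if
\[
A_L(\g)+kT(\g)-P\cdot[\g]<0 .
\]
Such a loop exists if and only if $k<\alpha(P)$, and a standard one exists if and only if $k<\as(P)$. The condition survives $C^1$-small perturbations and the smoothing of corners.

We first realize a standard loop as the only recurrent orbit of a flow. The averaging step in the proof is the usual one behind Sullivan's duality \cite{Sullivan}.

\begin{Lem}\label{lem:flow}
Let $\g$ be a standard loop. There is a smooth nowhere vanishing vector field $X$ on $\T^n$ with $\dot\g=X(\g)$ and with the following property. For every continuous function $\varphi$ with $\int_0^{T(\g)}\varphi(\g(t))\,dt<0$ there is $u\in C^\infty(\T^n)$ such that $Du\cdot X>\varphi$ on $\T^n$.
\end{Lem}

\begin{proof}
Every forward orbit of
\[
X_0=\partial_{x_1}+\sum_{j=2}^n\sin^2(\pi x_j)\,\partial_{x_j}
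\]
converges to the closed orbit $\T^1\times\{0\}$. Choose a diffeomorphism $\psi$ mapping this circle onto the image of $\g$. After composing with $x_1\mapsto-x_1$, we may assume that the orientations of the two circles agree. Then there is a smooth function $a>0$ such that $X=a\,\psi_*X_0$ satisfies $\dot\g=X(\g)$.

Let $\Phi_t$ be the flow of $X$. All its recurrent points lie on $\g$. By Poincar\'e recurrence, its only invariant probability measure is the time average $\mu$ along $\g$.

Let $\varphi$ be as in the statement, so that $\int\varphi\,d\mu<0$. Increasing it slightly, we may assume that it is smooth. There is $\tau>0$ such that
\[
\frac1\tau\int_0^\tau\varphi(\Phi_t(x))\,dt<0\qquad\text{for all }x .
\]
Otherwise, a weak limit of averages along longer and longer orbit segments would be an invariant probability measure for which $\varphi$ has non-negative integral. Set
\[
u(x)=-\frac1\tau\int_0^\tau(\tau-t)\,\varphi(\Phi_t(x))\,dt .
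\]
Integration by parts gives
\[
Du\cdot X=-\frac1\tau\int_0^\tau(\tau-t)\frac{d}{dt}(\varphi\circ\Phi_t)\,dt
=\varphi-\frac1\tau\int_0^\tau\varphi\circ\Phi_t\,dt>\varphi . \qedhere
\]
\end{proof}

Put
\[
e:=\max_x\min_pH(x,p)=-\min_xL(x,0).
\]

\begin{Prop}\label{prop:ineq}
For all $n\geq2$ and $P\in\R^n$ we have $e\leq\as(P)\leq\sigma(P)\leq\alpha(P)$. If $H$ is reversible, then $\min\alpha=e$.
\end{Prop}

\begin{proof}
Let $x_0$ minimize $L(\cdot,0)$. Parametrize the translate of $\T^1\times\{0\}$ through $x_0$ so that it spends a time $R$ at distance $O(1/R)$ from $x_0$ with speed $O(1/R)$, and runs through the rest in unit time with bounded speed. This is a standard loop, and the quotient in \eqref{eq:loops} tends to $e$ as $R\to\infty$. Hence $e\leq\as(P)$.

Let $k<\as(P)$, and let $\g$ be a $(P,k)$-negative standard loop. Apply Lemma \ref{lem:flow} with $\varphi(x)=L(x,X(x))+k-P\cdot X(x)$. By Fenchel's inequality,
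\[
H(x,P+Du)\geq(P+Du)\cdot X-L(x,X)>k
\]
everywhere. Hence $\as(P)\leq\sigma(P)$. The inequality $\sigma\leq\alpha$ follows from \eqref{eq:minmax}, as noted in the introduction.

If $H$ is reversible, then $H(x,0)=\min_pH(x,p)$. Taking $u=0$ in \eqref{eq:minmax} gives $\alpha(0)\leq e$.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Proposition \ref{prop:ineq} it suffices to show that $\as\geq\alpha$. Let $k<\alpha(P)$, and let $\g$ be a $(P,k)$-negative loop. Choose a basis $h_1,\dots,h_n$ of $\Z^n$ such that $[\g]=mh_1$ with $m\geq0$. Fix a loop $\g'$ of class $h_2$ based at $\g(0)$.

The loop that runs $N$ times through $\g$ and then once through $\g'$ is $(P,k)$-negative for large $N$. Its class $Nmh_1+h_2$ is primitive. After smoothing the corners and making a $C^1$-small perturbation, we may assume that it is an embedding.

This embedded loop is homotopic to a linear circle of the same class. In dimension at least four, homotopic embedded circles are ambient isotopic, by general position and isotopy extension \cite{Hirsch}. A linear circle of primitive class is carried onto $\T^1\times\{0\}$ by an affine automorphism of $\T^n$. So our loop is standard, and $\as(P)>k$.
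\end{proof}

\section{Standard loops in dimensions two and three}\label{sec:low}

We now recover a standard loop from a supersolution. In dimension three we use a result on surface dynamics. A periodic orbit $O$ of a homeomorphism $f$ of $\T^2$ is \emph{topologically monotone} if $f$ is isotopic relative to $O$ to a homeomorphism of finite order.

\begin{Theo}[Parwani \cite{Parwani}]\label{thm:parwani}
Let $f$ be a homeomorphism of $\T^2$ isotopic to the identity. If $f$ has a periodic orbit with non-zero rotation vector, then it has a topologically monotone periodic orbit with the same rotation vector.
\end{Theo}

We need the following consequence, whose proof comes after that of Theorem C.

\begin{Lem}\label{lem:monotone}
Let $X$ be a smooth vector field on $\T^3$, and let $\eta$ be a closed $1$-form with rational periods such that $\eta(X)>0$. If $X$ has a closed orbit, then it has one that is a standard loop.
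\end{Lem}

\begin{proof}[Proof of Theorem C]
For $n\geq4$ we have already proved that $\as=\sigma=\alpha$.

Let $n\in\{2,3\}$, and suppose that $e<k<\sigma(P)$. Choose a smooth $u$ with $H(x,P+Du)>k$ everywhere. The vector field $X=\partial_pH(x,P+Du)$ gives equality in Fenchel's inequality, so
\begin{equation}\label{eq:cone}
L(x,X)+k<(P+Du)\cdot X\qquad\text{on }\T^n .
\end{equation}
A field satisfying \eqref{eq:cone} has no zeros, since $L(x,0)+k>0$. Each of its closed orbits is $(P,k)$-negative, as one sees by integration. Condition \eqref{eq:cone} is $C^0$-open in $X$. By smoothing and the elementary $C^0$ closing lemma, we may therefore take $X$ to be smooth and to have a closed orbit.

(1) Let $n=2$. A closed orbit of a field without zeros does not bound a disc, and an essential simple closed curve on $\T^2$ is standard. So $\as(P)>k$ whenever $e<k<\sigma(P)$. Together with $e\leq\as\leq\sigma$, this gives $\as=\sigma$.

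(2) Let $n=3$ and $\min\alpha<k<\sigma(P)$. Note that $k>e$. The open set $\{\alpha<k\}$ is not empty, so it contains a class $Q$ with $P-Q\in\Q^3$. By \eqref{eq:minmax} there is a smooth $w$ with $H(x,Q+Dw)<k$. Fenchel's inequality and \eqref{eq:cone} give
\[
(Q+Dw)\cdot X<L(x,X)+k<(P+Du)\cdot X .
\]
Thus $\eta=(P-Q)\cdot dx+d(u-w)$ is closed, has rational periods and is positive on $X$. By Lemma \ref{lem:monotone}, $X$ has a standard closed orbit, so $\as(P)>k$. This proves the first assertion. If $H$ is reversible, the remaining case is $\sigma(P)\leq\min\alpha=e$, and there Proposition \ref{prop:ineq} gives $\sigma(P)=\as(P)=e$.

(3) Let $n=2$ and $\min\alpha<k<\alpha(P)$. Take a $(P,k)$-negative loop, and perturb it to an immersion with finitely many transverse double points. Cutting repeatedly at double points decomposes it into simple loops. Action, period and homology class are additive, so one of these loops is $(P,k)$-negative. It is not contractible, since otherwise it would be $(Q,k)$-negative for every $Q$, contrary to $k>\min\alpha$. Smoothing its corners makes it standard. Hence $\sigma(P)\geq\as(P)>k$. If $H$ is reversible, the remaining case is $\alpha(P)=e$, which is covered by Proposition \ref{prop:ineq}.
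\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:monotone}]
The form $\eta$ has no zeros, so it is not exact. Multiply it by a positive constant so that its group of periods is $\Z$. It then defines a fibration $\T^3\to\R/\Z$ with connected fibre $F$, transverse to $X$. By the homotopy sequence, $\pi_1(F)\cong\Z^2$, so $F$ is a torus. The first return map $f:F\to F$ acts trivially on $\pi_1(F)$, because $\pi_1(\T^3)$ is abelian. Hence $f$ is isotopic to the identity.

By assumption $f$ has a periodic orbit. We claim that it has a topologically monotone one, $O$. If the rotation vector is not integral, this is Theorem \ref{thm:parwani}. If it is integral, some lift of $f$ to the plane has a periodic point, and hence a fixed point by Brouwer's theorem. So $f$ has a fixed point. It is isotopic to the identity relative to that point, because the mapping class group of the once-marked torus acts faithfully on homology.

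The mapping class of $f$ on $(F,O)$ has finite order. By Nielsen realization for cyclic groups \cite[Chapter 7]{FM}, $f$ is smoothly isotopic relative to $O$ to an automorphism $R$ of some complex structure on $F$. Since $R$ acts trivially on homology, it is a translation of this elliptic curve.

The isotopy gives a diffeomorphism from $\T^3$ to the mapping torus of $R$, which carries the closed orbit of $X$ through $O$ to the suspension of $O$. The mapping torus of a translation is a flat three-torus on which the suspension flow is linear. So the suspension of $O$ is a linear circle, and the orbit is standard.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:riem}]
For $H=\frac12|p|^2_g$ we have $\sigma=\frac12\|\cdot\|_-^2$ and $\alpha=\frac12\|\cdot\|_+^2$. Consider a standard loop of length $l$, oriented so that $b=P\cdot[\g]\geq0$. The supremum of the quotient in \eqref{eq:loops} over its parametrizations is
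\[
\sup_{s>0}\Big(\frac{sb}{l}-\frac{s^2}2\Big)=\frac{b^2}{2l^2}.
\]
The formula now follows from Theorem C (1) and (2). The last assertion follows from Theorems A, B and C (3).
\end{proof}

\section{Disjunction of convex sublevels}\label{sec:disj}

In this section we prove Theorem D. Write $K_i=\{H_i\leq0\}$, and let $L_i$ be the Lagrangian of $H_i$. Condition (2) enters through the following lemma.

\begin{Lem}\label{lem:farkas}
Let $n\geq4$, and suppose that $\{\alpha_1\leq0\}\cap\{\alpha_2\leq0\}=\emptyset$. Then there are standard loops $\g_1,\g_2$ with $[\g_2]=-[\g_1]$ and $A_{L_1}(\g_1)+A_{L_2}(\g_2)<0$.
\end{Lem}

\begin{proof}
By \eqref{eq:loops}, the system of linear inequalities
\[
P\cdot[\g]\leq A_{L_i}(\g)\qquad(i=1,2,\ \g\text{ any loop})
\]
has no solution $P$. Loops whose classes are the standard basis vectors and their negatives already confine $P$ to a compact set. Hence some finite subsystem has no solution. Let it be given by the loops $c_j$ and the indices $i(j)$.

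By Farkas' lemma there are $\lambda_j\geq0$ with
\[
\sum_j\lambda_j[c_j]=0,\qquad\sum_j\lambda_jA_{L_{i(j)}}(c_j)<0 .
\]
The first condition defines a rational polyhedral cone, so we may take the $\lambda_j$ to be integers.

For $i=1,2$ form a loop based at $0$ as follows. For each $j$ with $i(j)=i$, go to $c_j$ along a fixed arc, run $N\lambda_j$ times through $c_j$, and return along the same arc. The two loops have classes $Nmh_1$ and $-Nmh_1$, for some $m\geq0$ and some basis $h_1,\dots,h_n$ of $\Z^n$ independent of $N$. Append to them fixed loops of classes $h_2$ and $-h_2$ respectively. The classes are now primitive and opposite, and the total action tends to $-\infty$ as $N\to\infty$. As in the proof of Theorem A, a small perturbation makes both loops standard.
\end{proof}

\begin{proof}[Proof of Theorem D]
(1)$\Rightarrow$(2). By compactness, $\Psi(\{H_2\leq\e\})$ is disjoint from $\{H_1\leq\e\}$ for some $\e>0$. Suppose that $\alpha_1(P)\leq0$ and $\alpha_2(P)\leq0$. By \eqref{eq:minmax}, each set $\{H_i\leq\e\}$ contains the graph of a closed $1$-form of class $P$. One such graph meets every Hamiltonian image of another, by the Lagrangian intersection theorem \cite{Chaperon,LS} and a translation along the fibres. This is a contradiction.

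(2)$\Rightarrow$(1). Take $\g_1,\g_2$ from Lemma \ref{lem:farkas}. The reverse of $\g_2$ is homotopic to $\g_1$. As $n\geq4$, there is a diffeomorphism $\psi$, isotopic to the identity, that maps the image of $\g_2$ onto that of $\g_1$ with the opposite orientation. Its cotangent lift is Hamiltonian. Pushing $H_2$, $L_2$ and $\g_2$ forward by $\psi$ does not change $A_{L_2}(\g_2)$. So we may assume that $\g_2$ runs backwards through the image of $\g_1$.

Let $X$ be given by Lemma \ref{lem:flow} for $\g_1$. Choose a smooth function $a>0$ on $\T^n$ with $\dot\g_2=-(aX)(\g_2)$, and put
\[
\varphi(x)=L_1(x,X)+\frac1a\,L_2(x,-aX).
\]
A change of time variable gives
\[
\int_0^{T(\g_1)}\varphi(\g_1(t))\,dt=A_{L_1}(\g_1)+A_{L_2}(\g_2)<0 .
\]
So there is a smooth $u$ with $Du\cdot X>\varphi$. By Fenchel's inequality,
\[
p\cdot X\leq L_1(x,X)\ \text{ on }K_1,\qquad p\cdot X\geq-\frac1a\,L_2(x,-aX)\ \text{ on }K_2 .
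\]
For $(x,p)\in K_2$ it follows that $(p+Du(x))\cdot X>L_1(x,X)$. Thus the Hamiltonian diffeomorphism $(x,p)\mapsto(x,p+Du(x))$ moves $K_2$ off $K_1$. Finally, cut off the generating Hamiltonians outside a compact neighbourhood of the set swept out by $K_2$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Example with $\sigma<\alpha$ on $\T^3$}

We prove Theorem B. As in Hedlund's example \cite{Hedlund,Bangert}, the metric makes three closed curves very short. Here the three curves are knotted.

Consider the box $B=[\frac12,1]\times[\frac18,\frac38]^2$. Join the centres of its faces $\{x_1=\frac12\}$ and $\{x_1=1\}$ by a smooth arc through its interior, tied in a trefoil and parallel to the $x_1$-axis near its ends. Together with the segment $[0,\frac12]\times\{(\frac14,\frac14)\}$, this arc forms a smooth loop $\g_1$ in $\T^3$ of class $(1,0,0)$.

Let $N\subset B$ be a thin relatively open tubular neighbourhood of the arc, meeting $\partial B$ in one disc on each of the two faces. Then $B\setminus N$ is a trefoil exterior. The set
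\[
S_1=\big([\tfrac12,1]\times\T^2\big)\setminus N
\]
is a compact wall pierced by a knotted tunnel.

Define $\g_2,\g_3$ and $S_2,S_3$ by permuting the coordinates cyclically. Both $\g_2$ and $\g_3$ lie in $\{\frac18<x_1<\frac38\}$. By this and symmetry, $\Gamma=\g_1\cup\g_2\cup\g_3$ is disjoint from $S=S_1\cup S_2\cup S_3$. Fix $\delta\in(0,\frac14)$ such that the closed $\delta$-neighbourhood of $S$ misses $\Gamma$, and let $l_0$ be the Euclidean length of $\g_1$.

For $\e\in(0,1)$ choose a smooth function $\rho:\T^3\to[\e,1]$ that equals $\e$ on $\Gamma$ and $1$ on the $\delta$-neighbourhood of $S$. Put $g=\rho^2\,dx^2$. Integrating a closed form over the loops $\g_i$ gives
\begin{equation}\label{eq:plus}
\|P\|_+\geq\frac{\max_i|P_i|}{\e l_0}.
\end{equation}
In contrast, $\|\cdot\|_-$ is bounded independently of $\e$.

\begin{Prop}\label{prop:minus}
For every $P\in\R^3$ we have $\|P\|_-\leq(|P_1|+|P_2|+|P_3|)/\delta$.
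\end{Prop}

We need two lemmas. Call a smooth properly embedded line $\ell\subset\R^3$ \emph{unknotted} if $\pi_1(\R^3\setminus\ell)\cong\Z$. The first lemma is a form of Schubert's theorem that satellite knots are non-trivial \cite{Schubert}.

\begin{Lem}\label{lem:knot}
Let $\ell$ be unknotted, and let $E\subset\R^3\setminus\ell$ be a compact submanifold with piecewise smooth boundary, homeomorphic to a trefoil exterior. Then $H_1(E)\to H_1(\R^3\setminus\ell)$ is zero.
\end{Lem}

\begin{proof}
Put $Y=\R^3\setminus\ell$ and $Z=Y\setminus\operatorname{int}E$. The torus $\partial E$ is $\pi_1$-injective in $E$. If it were also $\pi_1$-injective in $Z$, then $\pi_1(Y)\cong\Z$ would be an amalgamated product containing the non-abelian group $\pi_1(E)$. So it is not. By the loop theorem \cite{Hempel}, some essential simple closed curve $c\subset\partial E$ bounds a disc in $Z$.

The Mayer--Vietoris map
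\[
H_1(\partial E)\longrightarrow H_1(E)\oplus H_1(\R^3\setminus\operatorname{int}E)
\]
is an isomorphism. The class $[c]$ is primitive, and the second component of its image is zero. Hence $[c]$ generates $H_1(E)\cong\Z$. But $c$ bounds a disc in $Y$.
\end{proof}

For $j\in\Z$, let $W_j$ be the part of the preimage of $S_1$ in $\R^3$ that lies in the slab $\{j+\frac12\leq x_1\leq j+1\}$.

\begin{Lem}\label{lem:wall}
Let $\ell$ be unknotted, and suppose that $x_1$ tends to $-\infty$ along one end of $\ell$ and to $+\infty$ along the other. Then $\ell$ meets every $W_j$.
\end{Lem}

\begin{proof}
Suppose that $\ell$ misses $W_j$. Its intersection with the plane $\{x_1=j+\frac12\}$ is compact, and lies in finitely many of the open discs through which the lifts of $N$ enter the slab. The intersection number of $\ell$ with the plane is $\pm1$. So its intersection number with one of these discs, $D$, is not zero.

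This number is the linking number of $\partial D$ with $\ell$. Hence $\partial D$ is non-zero in $H_1(\R^3\setminus\ell)$. On the other hand, $\partial D$ lies in a lift of $B\setminus N$, and this lift is contained in $W_j$. This contradicts Lemma \ref{lem:knot}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:minus}]
Let $\omega$ be a closed $1$-form of class $P$ with $\Lambda=\min|\omega|_g>0$. Let $X$ be the vector field $g$-dual to $\omega/|\omega|_g^2$. Then
\[
\omega(X)=1,\qquad|X|_g\leq1/\Lambda .
\]

On $\R^3$ write $\omega=dG$. The lifted flow of $X$ increases $G$ at unit rate, so it gives a diffeomorphism $G^{-1}(0)\times\R\to\R^3$. The surface $G^{-1}(0)$ is therefore contractible, and hence is a plane. It follows that every lifted orbit is an unknotted line.

Take an ergodic invariant probability measure $\mu$ of $X$, and put $v=\int X\,d\mu\in\R^3$. Exact forms evaluated on $X$ have mean zero, so
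\[
P\cdot v=\int\omega(X)\,d\mu=1 .
\]
By Birkhoff's theorem, some lifted orbit $x(t)$ satisfies $x(t)/t\to v$ as $t\to+\infty$ and as $t\to-\infty$. We claim that
\begin{equation}\label{eq:speed}
|v_i|\leq\frac1{\delta\Lambda},\qquad i=1,2,3 .
\end{equation}

By symmetry it suffices to treat $i=1$, and we may assume that $v_1\neq0$. By Lemma \ref{lem:wall}, for each $j\geq1$ there is a time $t_j$ with $x(t_j)\in W_j$. Then $|t_j|\to\infty$ and $j/t_j\to v_1$. So $t_1,\dots,t_J$ lie in an interval $I_J$ of length $(1+o(1))J/|v_1|$, as $J\to\infty$.

The Euclidean balls of radius $\delta$ about the points $x(t_j)$ are pairwise disjoint, since the first coordinates of their centres differ by at least $\frac12$. The metric $g$ is Euclidean on these balls. For $J\geq2$, the arc $x(I_J)$ has length at least $\delta$ in each of the first $J$ of them. Therefore
\[
\delta J\leq\length_g\big(x(I_J)\big)\leq\frac{(1+o(1))J}{\Lambda|v_1|},
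\]
which proves \eqref{eq:speed}. We conclude that
\[
1=P\cdot v\leq\frac{|P_1|+|P_2|+|P_3|}{\delta\Lambda}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem B]
(1) By \eqref{eq:plus} and Proposition \ref{prop:minus},
\[
\|P\|_-\leq\frac{3\e l_0}{\delta}\,\|P\|_+ .
\]
The constants $l_0$ and $\delta$ do not depend on $\e$, so it suffices to take $\e$ small.

(2) Choose $\e$ and $s$ with $\e l_0<s<\delta$. Put $P=(s,0,0)$ and $V=-\frac12\rho^2$. Then $H(x,p)>0$ if and only if $|p|_g>1$. Since $\|P\|_-\leq s/\delta<1$, we get $\sigma(P)\leq0$.

On the other hand, for every smooth $u$ there is a point of $\g_1$ at which $|P+Du|\geq s/l_0$. Hence
\[
\alpha(P)\geq\tfrac12\big(s^2/l_0^2-\e^2\big)>0 .
\]
Both $\sigma(P)$ and $\alpha(P)$ are $1$-Lipschitz functions of $V$ in the uniform norm, so the strict inequality persists near $V$.
\end{proof}

\begin{Rem}
The knots cannot be dispensed with. If the same construction is made with straight tunnels, then the $\g_i$ are standard, and Corollary \ref{cor:riem} gives $\|P\|_-\geq\max_i|P_i|/\e$.
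\end{Rem}

\begin{Rem}
The gap disappears when a free particle is added. The Hamiltonian $H(x,p)+\frac12p_4^2$ on $T^*\T^4$ has critical value $\alpha(P)$ at the class $(P,0)$, and Theorem A applies to it. So, unlike $\alpha$, the function $\sigma$ changes under stabilization.
\end{Rem}

\subsection{Example with $\sigma<\alpha$ on $\T^2$}

By Theorem C (3), a gap in dimension two requires a non-reversible Hamiltonian and a class at which $\alpha$ is minimal. We include an example for completeness.

Let $a:\R^2\to\R^2$ be smooth, supported in the unit disc, and equal to a unit tangent field on the circle of radius $\frac12$. Put $C=\int|\operatorname{curl}a|$. For $r\in(0,\frac14)$ and $z\in\Z^2$ let $a_z(x)=a((x-z)/r)$, and set
\[
b=\sum_za_z,\qquad H(x,p)=\tfrac12|p-b(x)|^2,\qquad L(x,v)=\tfrac12|v|^2+b(x)\cdot v .
\]
Running through the circle of radius $r/2$ with velocity $-b$ shows that $\alpha\geq\frac12$ everywhere.

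Let $\g$ be a standard loop. A lift $\ell$ of $\g$ is a properly embedded line in $\R^2$, and
\[
\int_\g b\cdot dx=\sum_{z\in\Z^2/\Z[\g]}\int_\ell a_z\cdot dx .
\]
By Stokes' theorem on one side of $\ell$, each term has modulus at most $Cr$. The supports of the $a_z$ are at least $\frac12$ apart, and $\length(\g)\geq1$. So at most $2\length(\g)+1\leq3\length(\g)$ terms are non-zero. Consequently
\[
A_L(\g)\geq\int_0^{T(\g)}\big(\tfrac12|\dot\g|^2-3Cr|\dot\g|\big)\,dt\geq-\tfrac92C^2r^2\,T(\g).
\]
By Theorem C (1), $\sigma(0)=\as(0)\leq\frac92C^2r^2$. For small $r$ this is less than $\alpha(0)$.

\begin{thebibliography}{99}

\bibitem{Bangert} V.~Bangert, \emph{Minimal geodesics}, Ergodic Theory Dynam. Systems \textbf{10} (1990), 263--286.

\bibitem{Chaperon} M.~Chaperon, \emph{Quelques questions de g\'eom\'etrie symplectique}, S\'eminaire Bourbaki 1982/83, Ast\'erisque \textbf{105--106} (1983), 231--249.

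\bibitem{CIPP} G.~Contreras, R.~Iturriaga, G.~P. Paternain and M.~Paternain, \emph{Lagrangian graphs, minimizing measures and Ma\~n\'e's critical values}, Geom. Funct. Anal. \textbf{8} (1998), 788--809.

\bibitem{Eliashberg} Y.~Eliashberg, \emph{New invariants of open symplectic and contact manifolds}, J. Amer. Math. Soc. \textbf{4} (1991), 513--520.

\bibitem{EP} Y.~Eliashberg and L.~Polterovich, \emph{Partially ordered groups and geometry of contact transformations}, Geom. Funct. Anal. \textbf{10} (2000), 1448--1476.

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{GO} D.~A. Gomes and A.~M. Oberman, \emph{Computing the effective Hamiltonian using a variational approach}, SIAM J. Control Optim. \textbf{43} (2004), 792--812.

\bibitem{Hedlund} G.~A. Hedlund, \emph{Geodesics on a two-dimensional Riemannian manifold with periodic coefficients}, Ann. of Math. (2) \textbf{33} (1932), 719--739.

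\bibitem{Hempel} J.~Hempel, \emph{$3$-Manifolds}, Ann. of Math. Studies 86, Princeton University Press, 1976.

\bibitem{Hirsch} M.~W. Hirsch, \emph{Differential topology}, Graduate Texts in Mathematics 33, Springer, 1976.

\bibitem{LS} F.~Laudenbach and J.-C. Sikorav, \emph{Persistance d'intersection avec la section nulle au cours d'une isotopie hamiltonienne dans un fibr\'e cotangent}, Invent. Math. \textbf{82} (1985), 349--357.

\bibitem{LPV} P.-L. Lions, G.~Papanicolaou and S.~R.~S. Varadhan, \emph{Homogenization of Hamilton--Jacobi equations}, unpublished manuscript, 1987.

\bibitem{Mather} J.~N. Mather, \emph{Action minimizing invariant measures for positive definite Lagrangian systems}, Math. Z. \textbf{207} (1991), 169--207.

\bibitem{Parwani} K.~Parwani, \emph{Monotone periodic orbits for torus homeomorphisms}, Proc. Amer. Math. Soc. \textbf{133} (2005), 1677--1683.

\bibitem{PPS} G.~P. Paternain, L.~Polterovich and K.~F. Siburg, \emph{Boundary rigidity for Lagrangian submanifolds, non-removable intersections, and Aubry--Mather theory}, Mosc. Math. J. \textbf{3} (2003), 593--619.

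\bibitem{Schubert} H.~Schubert, \emph{Knoten und Vollringe}, Acta Math. \textbf{90} (1953), 131--286.

\bibitem{Sikorav} J.-C. Sikorav, \emph{Rigidit\'e symplectique dans le cotangent de $T^n$}, Duke Math. J. \textbf{59} (1989), 759--763.

\bibitem{Sullivan} D.~Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976), 225--255.

\bibitem{Viterbo} C.~Viterbo, \emph{Symplectic homogenization}, J. \'Ec. polytech. Math. \textbf{10} (2023), 67--140.

\end{thebibliography}

\end{document}
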